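\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\re}{{\rm Re}\,}

\title{Weak Limits and Whitham Modulation for the Benjamin-Ono Equation on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the weak limits of solutions of the Benjamin-Ono equation as the dispersion tends to zero, for arbitrary families of initial data bounded in $L^2(\R)$. The data may oscillate on any scale. The local density of states of the Lax operator converges to a solution of the free transport equation, and its initial value is exactly the information which determines the weak limit at all times. We then justify Whitham's modulation equations globally in time. If the datum has bounded variation, or is a modulated multi-phase wave train, then at every time the solution is locally close, in mean square, to a multi-phase wave whose parameters are the branches of a multivalued solution of Burgers' equation.
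\end{abstract}

\section{Introduction}

This paper is concerned with the limit $h\to0$ in the Benjamin-Ono problem
$$
\left\{
\begin{array}{l}
\partial_tu+\frac h2\mathcal{H}\partial_x^2u+u\partial_xu=0,\quad x\in\R,\;\; t\in\R,\\
u(x,0)=\phi^h(x),
\end{array}
\right.
\eqno{(1.1)}
$$
where $\mathcal H$ is the Hilbert transform and the real data $\phi^h$ are only assumed to be bounded in $L^2(\R)$.

For fixed $h$ this model of internal waves \cite{B,O} is well understood. It is globally well-posed in $L^2(\R)$ by Ionescu and Kenig \cite{IK}, and Cui and Kenig \cite{CK} proved that the flow is weakly continuous: the weak limit of the data determines the weak limit of the solutions. Their motivation was the long-time dynamics near solitons. Since then, integrability has given well-posedness in $H^s$, $s>-1/2$ \cite{KLV}, asymptotic stability of multisolitons in $L^2$ \cite{BKV}, and soliton resolution for decaying data \cite{GGM}.

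By scaling, the limit $h\to0$ describes solutions of one fixed equation which have mass of order $1/h$ and are observed over distances and times of order $1/h$. On this hydrodynamic scale weak continuity fails. Oscillations of wavelength $h$ appear spontaneously, and those present in the data affect the later weak limit. We ask what replaces the theorem of \cite{CK}, and what the oscillations look like.

Two formal theories address these questions. Generalized hydrodynamics and the theory of soliton gases \cite{El,Sp} predict a kinetic equation for the local density of states of the Lax operator. Theorems of this kind are known for some discrete models, such as hard rods \cite{BDS} and the box-ball system \cite{CS}. Whitham's theory \cite{W} predicts that the solution is locally a multi-phase wave with slowly varying parameters. For (1.1) these waves were found by Satsuma and Ishimori \cite{SI}. Dobrokhotov and Krichever \cite{DK} showed formally that each parameter obeys Burgers' equation; see also \cite{Mat}.

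The rigorous results for (1.1) that we know of concern data without fast oscillations. Miller and Xu \cite{MX} found the weak limit for approximations of a single bump. G\'erard \cite{G2} found it for every datum in $L^2\cap L^\infty$ by means of his explicit formula \cite{G1}, and Chen \cite{Ch} allowed some unbounded data. For the circle see \cite{Ga,Mae}. The oscillations themselves were described by Blackstone, Gassot, G\'erard and Miller \cite{BGGM} for a class of rational data. Here we establish the kinetic equation for all $L^2$-bounded data, and Whitham's description for rough data and for wave trains.

To state the results, let $L=hD+T_v$ be the Lax operator of a real $v\in L^2$ on the Hardy space $L^2_+$. For $F\in C_c(\R)$ the operator $F(L)\Pi$ has a continuous kernel (see Section 2). The {\em local density of states} is the positive measure $\rho(x,d\lambda)$ given by
$$
\int F(\lambda)\,\rho(x,d\lambda)=2\pi h\,[F(L)\Pi](x,x).
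$$
If $v=0$ then $\rho=\chi_{\{\lambda>0\}}d\lambda$. Throughout, $h$ runs over a sequence tending to $0$. We say that a bounded family $v^h$ in $L^2$ has the {\em profile} $f\in L^\infty(\R^2)$ if its densities of states satisfy $\rho^h(x,d\lambda)dx\to f(x,\lambda)d\lambda dx$ vaguely. For $0\le f\le1$ we put
$$
g=\chi_{\{\lambda>0\}}-f,\qquad \mathcal M(f)=2\iint\lambda g\,d\lambda dx,
$$
and note that $\lambda g\ge0$. The family is called {\em saturated} if $\|v^h\|_2^2\to\mathcal M(f)$.
\medskip

{\bf Theorem 1.1}\ \ {\em Let $\phi^h$ be bounded in $L^2(\R)$, and let $u^h$ be the solutions of $(1.1)$.

$(i)$ A subsequence of $\phi^h$ has a profile $f_0$. Along it, $\mathcal M(f_0)\le\liminf\|\phi^h\|_2^2$, and $0\le f_0\le 1$.

$(ii)$ Suppose that $\phi^h$ has the profile $f_0$, and let $t_h\to t\in\R$. Then $u^h(t_h)$ has the profile
$$
f(x,\lambda,t)=f_0(x-\lambda t,\lambda),\qquad\mbox{so that}\quad \partial_tf+\lambda\partial_xf=0,
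\eqno{(1.2)}
$$
and
$$
u^h(t_h)\to\int g(\cdot,\lambda,t)\,d\lambda\quad\mbox{weakly in }L^2(\R).
\eqno{(1.3)}
$$
If $\phi^h$ is saturated then so is $u^h(t_h)$, and $u^h(t_h)^2\to2\int\lambda g(\cdot,\lambda,t)d\lambda$ narrowly.

$(iii)$ Two families of data which have profiles give the same weak limit $(1.3)$ for all $t\in\R$ if and only if their profiles are equal.}
\medskip

Every $f_0$ with $0\le f_0\le1$ and $\mathcal M(f_0)<\infty$ occurs; see the last remark of Section 5.

We next recall the multi-phase waves. A {\em finite-gap set} is a set
$$
\Sigma=[\lambda_0,\mu_1]\cup\dots\cup[\lambda_{N-1},\mu_N]\cup[\lambda_N,\infty),\qquad N\ge0,
$$
with {\em edges} $\lambda_0<\mu_1<\lambda_1<\dots<\mu_N<\lambda_N$. Its wave numbers are $\kappa_j=\mu_j-\lambda_{j-1}$. Define positive numbers $\gamma_l$ and $\beta_j$ by
$$
G_\Sigma(z)=\frac{\prod_{j=1}^N(\mu_j-z)}{\prod_{l=0}^N(\lambda_l-z)}=\sum_{l=0}^N\frac{\gamma_l^2}{\lambda_l-z},\qquad\beta_j=G_\Sigma'(\mu_j)^{-1/2}.
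$$
For $\theta\in\T^N$ let $a\in\C^{N+1}$ be the solution (unique by Lemma 2.3) of
$$
\sum_l\gamma_la_l=1,\qquad\beta_j\sum_l\frac{\gamma_la_l}{\lambda_l-\mu_j}=e^{i\theta_j}a_{j-1}\quad(1\le j\le N),
\eqno{(1.4)}
$$
and put $U_\Sigma(\theta)=\lambda_N-\sum_j\kappa_j|a_{j-1}|^2$. The functions $y\mapsto U_\Sigma(\theta+\kappa y)$ are the $N$-phase waves of \cite{SI,DK}. For $N=0$ we get the constant $\lambda_0$, and for $N=1$ the periodic wave
$$
U_\Sigma(\theta)=\lambda_1-\frac{\kappa_1(1-r^2)}{1+r^2+2r\cos\theta},\qquad r^2=\frac{\lambda_1-\mu_1}{\lambda_1-\lambda_0}.
$$

{\bf Theorem 1.2}\ \ {\em Let $\phi^h$ be saturated and fix $t$. Suppose that for a.e. $x$ in an interval $J\subseteq\R$ the function $f(x,\cdot,t)$ is the characteristic function of a finite-gap set $\Sigma(x)$. Then for every $R>0$,
$$
\lim_{h\to0}\int_J\,\min_{\theta}\int_{-R}^R\big|u^h(x+hy,t)-U_{\Sigma(x)}(\theta+\kappa(x)y)\big|^2dy\,dx=0.
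\eqno{(1.5)}
$$
Let $J_0\subseteq J$ be the set where the $\kappa_j(x)$ are rationally independent; it contains all points with $N\le1$. Then for every bounded Lipschitz function $F$,
$$
F(u^h(x,t))\to\int_{\T^N}F(U_{\Sigma(x)}(\theta))\,d\theta\quad\mbox{$*$-weakly in }L^\infty(J_0).
\eqno{(1.6)}
$$}

We call $\phi^h$ a {\em modulated wave train} with spectrum $\Sigma_0(x)$ if it is bounded in $L^\infty$, equals a fixed $L^2$ function outside a fixed bounded interval, and almost every point has a neighborhood on which $N$ is constant, the edges of $\Sigma_0(x)$ are continuous, and
$$
\phi^h(x)=U_{\Sigma_0(x)}(\theta^h(x)),\qquad h\,\partial_x\theta^h=\kappa(x).
$$

{\bf Theorem 1.3}\ \ {\em Assume one of the following:

$(a)$ $\phi^h\to\phi$ strongly in $L^2$, and $\Sigma_0(x)=[\phi(x),\infty)$;

$(b)$ $\phi^h$ is a modulated wave train with spectrum $\Sigma_0(x)$.

\noindent Then $\phi^h$ is saturated, with profile $\chi_{\Sigma_0(x)}(\lambda)$. If in addition the edges are bounded and the set $\{(x,\lambda):\lambda\in\Sigma_0(x)\}$ has locally finite perimeter, then for every $t\in\R$ the conclusions of Theorem 1.2 hold with $J=\R$ and
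$$
\Sigma(x)=\{\lambda:\lambda\in\Sigma_0(x-\lambda t)\}\quad\mbox{up to null sets}.
\eqno{(1.7)}
$$}

The additional condition holds in case $(a)$ if $\phi$ is bounded and locally of bounded variation. It holds in case $(b)$ if there are finitely many pieces, on each of which the edges have bounded variation. By (1.7) the edges are the branches of a multivalued solution of $\partial_t\lambda+\lambda\partial_x\lambda=0$, which are the Whitham equations of \cite{DK}. No smallness or analyticity is needed, and the description persists through wave breaking and changes in the number of phases. In case $(a)$, (1.3) recovers the formula of \cite{G2}, which is Brenier's transport-collapse formula \cite{Br}. In case $(b)$, a wave train of mean zero tends weakly to $0$, while by Theorem 1.1 $(iii)$ the solutions do not. We do not determine the phase $\theta$ in (1.5), nor a rate of convergence. For rational data, \cite{BGGM} gives both.

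The proofs do not use the explicit formula. Theorem 1.1 rests on an identity (Lemma 3.1) by which the resolvent kernel of $L$ factors, up to an error of order $h$, into a holomorphic and an antiholomorphic part. This identity is a form of the commutation relation between $L$ and the position operator used in \cite{Su,G1,KLV}. The logarithm of the factored kernel is harmonic, and its boundary values give $f$. Theorem 1.2 comes from a rigidity property of states whose density takes only the values $0$ and $1$ (Lemma 3.4). Its model is the treatment of finite-gap potentials on the circle by G\'erard and Kappeler \cite{GK}. Spectral shift functions were used for the periodic problem by Moll \cite{Mo}.

Section 2 reviews the Lax operator and the waves, and Section 3 contains the estimates at a fixed time. Theorem 1.1 is proved in Section 4, and Theorems 1.2 and 1.3 in Section 5. Two facts on Herglotz functions are collected in the appendix.
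\medskip

{\bf Notations}:
\begin{itemize}
\item $\widehat v(\xi)=\int e^{-ix\xi}v\,dx$, $D=-i\partial_x$ and $\langle v,w\rangle=\int v\bar w$. The projections onto positive and negative frequencies are $\Pi$ and $\Pi_-$, so $\mathcal H=-i(\Pi-\Pi_-)$. We write $v_+=\Pi v$, $v_-=\Pi_-v$ and $T_vw=\Pi(vw)$.
\item Elements of $L^2_+=\Pi L^2$ are identified with their holomorphic extensions to the upper half-plane $\C_+$. Also $H^s_+=\Pi H^s$ and $L^2_-=\Pi_-L^2$.
\item For $\zeta\in\C_+$, $P_\zeta(x)=\im\zeta/(\pi|x-\zeta|^2)$ and $P_\zeta[v]=\int P_\zeta v$. The reproducing kernel is $e_\zeta(x)=i/(2\pi(x-\bar\zeta))$, so that $\langle w,e_\zeta\rangle=w(\zeta)$ for $w\in L^2_+$. We put $k_\zeta=e_\zeta/\|e_\zeta\|_2$; then $|k_\zeta|^2=P_\zeta$.
\item Vague (narrow) convergence of measures is tested against compactly supported (bounded) continuous functions. The first two moments of $\nu$ are $m_1(\nu)$ and $m_2(\nu)$. Haar measure on $\T^N$ has total mass $1$.
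\end{itemize}

\section{Review of the Lax operator and the waves}

All we need on the Cauchy problem is the following rescaled form of Theorem 1.1 of \cite{IK}. It defines the solutions considered in this paper.
\medskip

{\bf Theorem 2.1}\ \ {\em Let $h>0$. Real data in $H^\infty$ give global smooth solutions of $(1.1)$ with values in $H^\infty$. For every $T$ the solution map extends to a continuous map from real $L^2$ to $C([-T,T],L^2)$, and $\|u(t)\|_2$ is constant.} $\quad\Box$
\medskip

Let $v\in L^2$ be real. Since $\|T_vw\|_2\le\|v\|_2\|w\|_\infty$, the operator $L=hD+T_v$ is self-adjoint with domain $H^1_+$. Let $E$ be its spectral measure and $R(z)=(L-z)^{-1}$, $z\notin\R$. The resolvent is bounded from $L^2_+$ to $H^1_+$ and from $H^{-1}_+$ to $L^2_+$, and it depends continuously on $v\in L^2$. The map $\zeta\mapsto e_\zeta$ extends to a bounded continuous map from $\overline{\C_+}$ to $H^{-1}_+$. So for $\zeta,\eta\in\overline{\C_+}$ we may define
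$$
\rho(d\lambda;\zeta,\eta)=2\pi h\,(1+\lambda^2)\langle E(d\lambda)R(i)e_\eta,R(i)e_\zeta\rangle .
$$
This equals $2\pi h\langle E(d\lambda)e_\eta,e_\zeta\rangle$ for $\zeta,\eta\in\C_+$, and $\rho(x,d\lambda)=\rho(d\lambda;x,x)$. By the Cauchy-Schwarz inequality,
$$
2|\rho(\cdot\,;x,x')|\le\rho(x,\cdot)+\rho(x',\cdot).
\eqno{(2.1)}
$$

We denote by $\nu_\zeta$ the spectral measure of $k_\zeta$, a probability measure, and put
$$
G(\zeta,z)=\langle R(z)k_\zeta,k_\zeta\rangle=\int\frac{d\nu_\zeta(\lambda)}{\lambda-z},\qquad\psi_z=1-R(z)v_+ .
$$
The function $\psi_z(\zeta)$ is holomorphic in both variables and continuous up to real $\zeta$, and
$$
|\psi_z(\zeta)-1|\le\|v\|_2\,|\im z|^{-1}(4\pi\,\im\zeta)^{-1/2}.
\eqno{(2.2)}
$$
The next lemma is the time part of the Lax pair of Bock and Kruskal \cite{BK} and Nakamura \cite{N}.
\medskip

{\bf Lemma 2.2}\ \ {\em Let $u$ solve $(1.1)$, and let $\psi_z$ correspond to $v=u(t)$. Then for $\zeta\in\C_+$,}
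$$
\partial_t\psi_z+z\partial_\zeta\psi_z+\tfrac{ih}2\partial_\zeta^2\psi_z=(\partial_\zeta u_+)\psi_z .
\eqno{(2.3)}
$$

{\it Proof}:\ \ By Theorem 2.1 and Cauchy's estimates, the time integral of each term depends continuously on the datum in $L^2$. So we may take $u$ smooth and work on the real line. Let $\mathcal A=hD+u-z$ and $\mathcal B=\partial_t+z\partial_x+\frac{ih}2\partial_x^2$. A direct computation gives the operator identity
$$
\mathcal A\big(\mathcal B-(\partial_xu_+)\big)-\big(\mathcal B+(\partial_xu_-)\big)\mathcal A=-\big(\partial_tu+\tfrac h2\mathcal H\partial_x^2u+u\partial_xu\big)=0.
$$
By the definition of $\psi_z$ we have $\mathcal A\psi_z=-z+\Pi_-(u\psi_z)$. Hence the function $w=(\mathcal B-(\partial_xu_+))\psi_z\in H^1_+$ satisfies $\mathcal Aw\in L^2_-$. Thus $(L-z)w=0$, and $w=0$. $\quad\Box$
\medskip

We turn to the waves. Fix a finite-gap set $\Sigma$ and let $\nu_\Sigma=\sum\gamma_l^2\delta_{\lambda_l}$. This is a probability measure, and the boundary value of $\arg G_\Sigma$ from $\C_+$ is $\pi\chi_\Sigma$. For the rest of this section $m_1,m_2$ are the moments of $\nu_\Sigma$.

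Let $A={\rm diag}(\lambda_0,\dots,\lambda_N)$. Since $G_\Sigma(\mu_j)=0$, the vectors $\gamma$ and $\beta_j(A-\mu_j)^{-1}\gamma$, $1\le j\le N$, are orthonormal. Let $O$ be the orthogonal matrix with these rows. For any $a\in\C^{N+1}$ and $c=Oa$ we have
$$
(OAa)_0=m_1c_0+\sum_{j\ge1}\beta_jc_j,\qquad(OAa)_j=\mu_jc_j+\beta_jc_0\quad(j\ge1).
\eqno{(2.4)}
$$
Put $r_z(a)=\sum\gamma_la_l/(\lambda_l-z)$. Comparing residues we get, with $c'=Oa'$,
$$
\frac{r_z(a)\overline{r_{\bar z}(a')}}{G_\Sigma(z)}=\sum_{l=0}^N\frac{a_l\overline{a_l'}}{\lambda_l-z}-\sum_{j=1}^N\frac{c_j\overline{c_j'}}{\mu_j-z}.
\eqno{(2.5)}
$$
For $\omega\in\C^N$ let $W(\omega)a=(0,\omega_1a_0,\dots,\omega_Na_{N-1})$. With $\omega_j=e^{i\theta_j}$, the system (1.4) reads $(O-W)a=(1,0,\dots,0)$.
\medskip

{\bf Lemma 2.3}\ \ {\em $(a)$ The matrix $O-W(\omega)$ is invertible on the closed unit polydisc. The solution $a(\omega)$ is holomorphic near it, $a(0)=\gamma$, and on $\T^N$
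$$
U_\Sigma=2\,\re(\gamma\cdot Aa)-m_1.
\eqno{(2.6)}
$$

$(b)$ On $\T^N$ the vector $n=(-i\kappa\cdot\nabla_\theta+U_\Sigma-A)a$ agrees with a function which is antiholomorphic near the closed polydisc and vanishes at $\omega=0$.

$(c)$ $\int_{\T^N}U_\Sigma^2\,d\theta=2m_2-m_1^2$.}
\medskip

{\it Proof}:\ \ $(a)$ Suppose that $c=Oa=Wa$. Then $c_0=0$, and $|c|=|a|$ forces $a_N=0$ and $|c_j|=|a_{j-1}|$ for $j\ge1$. By (2.4),
$$
\sum_j\lambda_{j-1}|a_{j-1}|^2=\langle Aa,a\rangle=\sum_j\mu_j|a_{j-1}|^2,
$$
so $a=0$. For the solution of (1.4) on $\T^N$ we have instead $c_0=1$, $|c_j|=|a_{j-1}|$ and $|a_N|=1$. The same computation of $\langle Aa,a\rangle$ then gives (2.6).

$(b)$ By (2.4), (2.6) and $c_j=\omega_ja_{j-1}$,
$$
(On)_0=\sum_j\beta_j\bar c_j,\qquad(On)_j=\omega_jn_{j-1}-\beta_j\quad(j\ge1).
$$
So the identity $\langle n,a\rangle=\langle On,c\rangle$ reduces to $n_N\bar a_N=0$, and $n_N=0$. Therefore $n=W^*(On+\beta)$, where $\beta=(0,\beta_1,\dots,\beta_N)$. By $(a)$ the matrix $I-W^*O=(I-O^TW)^*$ is invertible on the closed polydisc, and $n=(I-W^*O)^{-1}W^*\beta$.

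$(c)$ By $(b)$, $(\lambda_l-\lambda_m)\int a_l\bar a_m=\int(a_l\bar n_m-n_l\bar a_m)=0$. Since $\sum\gamma_la_l=1$ and $\int a_l=\gamma_l$, the $a_l$ are orthonormal. Thus $p=\gamma\cdot Aa$ is holomorphic with $p(0)=m_1$ and $\int|p|^2=m_2$. Now use (2.6). $\quad\Box$

\section{Preliminary estimates}

We begin with the factorization. Put
$$
\Psi_z(\zeta,\eta)=-z^{-1}\psi_z(\zeta)\overline{\psi_{\bar z}(\eta)}.
$$
This kernel has rank one, in the sense that
$$
\Psi_z(x,x')\,\Psi_z(\zeta,\zeta)=\Psi_z(x,\zeta)\,\overline{\Psi_{\bar z}(x',\zeta)}.
\eqno{(3.1)}
$$

{\bf Lemma 3.1}\ \ {\em For $\zeta\in\C_+$ and $z\notin\R$,
$$
\|R(z)k_\zeta-\Psi_z(\cdot,\zeta)k_\zeta\|_2\le\frac{h}{\im\zeta\,|\im z|^2},
\eqno{(3.2)}
$$
and $|G(\zeta,z)-\Psi_z(\zeta,\zeta)|$ obeys the same bound. For $x,y\in\R$,}
$$
\int\frac{\rho(x,d\lambda)}{(\lambda-z)^2}=\Psi_z(x,x),
\eqno{(3.3)}
$$
$$
\int\Big(\frac2{(\lambda-z)^3}-\frac{iy}{(\lambda-z)^2}\Big)\rho(d\lambda;x+hy,x)=\partial_z\Psi_z(x+hy,x).
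\eqno{(3.4)}
$$

{\it Proof}:\ \ We first show that, for $\eta\in\C_+$,
$$
2\pi\big[hR(z)^2e_\eta-i(x-\bar\eta)R(z)e_\eta\big]=\Psi_z(\cdot,\eta).
\eqno{(3.5)}
$$
By continuity we may assume $v\in C_c^\infty$. Let $w=R(z)e_\eta$. Then
$$
(h\xi-z)\widehat w(\xi)+\widehat{vw}(\xi)=e^{-i\xi\bar\eta},\qquad\xi>0.
\eqno{(3.6)}
$$
As $\widehat{vw}\in H^1$, the formula $\widehat{w_1}=(\partial_\xi+i\bar\eta)\widehat w$ on $(0,\infty)$ defines an element $w_1\in H^1_+$. Moreover
$$
\alpha:=\widehat w(0+)=-z^{-1}\big(1-\langle R(z)e_\eta,v_+\rangle\big)=-z^{-1}\overline{\psi_{\bar z}(\eta)},
$$
and the jump of $\widehat w$ at $0$ gives $-i(x-\bar\eta)w=w_1+\alpha/2\pi$. Applying $\partial_\xi+i\bar\eta$ to (3.6) we get
$$
(L-z)w_1+hw+\frac\alpha{2\pi}v_+=0.
$$
Hence $w_1+hR(z)w=-\frac\alpha{2\pi}R(z)v_+$, which is (3.5).

Multiply (3.5) by $e_\eta$. Since $-2\pi i(x-\bar\eta)e_\eta=1$ and $\|2\pi e_\eta\|_\infty=1/\im\eta$, we obtain (3.2). Pairing with $k_\zeta$ gives the bound for $G$. Next, evaluating (3.5) at $\zeta\in\C_+$ gives
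$$
\int\Big(\frac1{(\lambda-z)^2}-\frac{i(\zeta-\bar\eta)}{h(\lambda-z)}\Big)\rho(d\lambda;\zeta,\eta)=\Psi_z(\zeta,\eta).
$$
Differentiate in $z$ and let $\zeta,\eta$ tend to real points to get (3.4). For (3.3) let $\zeta=\eta\to x$. The second term is then at most $4\pi\,\im\zeta\,\|R(z)e_\zeta\|_2\|e_\zeta\|_2=O((\im\zeta)^{1/2})$. $\quad\Box$
\medskip

{\bf Lemma 3.2}\ \ {\em We have
$$
Lk_\zeta=\big(v_+-v_+(\zeta)+P_\zeta[v]\big)k_\zeta+hDk_\zeta,\qquad\|Dk_\zeta\|_2\le1/\im\zeta.
\eqno{(3.7)}
$$
Consequently, along any sequence of triples $(h,v,\zeta)$ with $h/\im\zeta\to0$, the moment $m_2(\nu_\zeta)$ is bounded if and only if $P_\zeta[v^2]$ is, and in that case}
$$
m_1(\nu_\zeta)=P_\zeta[v]+o(1),\qquad2m_2(\nu_\zeta)-m_1(\nu_\zeta)^2=P_\zeta[v^2]+o(1).
\eqno{(3.8)}
$$

{\it Proof}:\ \ Since $\Pi(v_-k_\zeta)=\overline{v_+(\zeta)}k_\zeta$ and $P_\zeta[v]=2\,\re v_+(\zeta)$, we have (3.7). Let $w=v_+-v_+(\zeta)$. Then $P_\zeta[w]=P_\zeta[w^2]=0$ and $v=P_\zeta[v]+w+\bar w$. Hence $\langle T_vk_\zeta,k_\zeta\rangle=P_\zeta[v]$ and $2\|T_vk_\zeta\|_2^2=P_\zeta[v^2]+P_\zeta[v]^2$. $\quad\Box$
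\medskip

The remaining lemmas concern sequences of triples $(h,v,\zeta)$ with $h/\im\zeta\to0$. An affine change of the variable $x$ takes $\zeta$ to $i$ and $h$ to $h/\im\zeta$, and it preserves $\nu_\zeta$ and $\rho$. So in the proofs we assume $\zeta=i$ and $h\to0$, and write $k=k_i$, $P=P_i$ and $G^h=G(i,\cdot)$. Translation by $hy$ then has norm $1+o(1)$ on $L^p(P)=L^p(P\,dx)$, uniformly for bounded $y$.

For a probability measure $\nu$ with Stieltjes transform $G$, let $\xi_\nu:\R\to[0,1]$ be the function with $\arg G(z)=\pi P_z[\xi_\nu]$ on $\C_+$.
\medskip

{\bf Lemma 3.3}\ \ {\em Suppose that $h/\im\zeta\to0$ and that $\nu_\zeta$ converges narrowly to $\nu$. Let $\bar\rho(d\lambda)=\int P_\zeta(x)\rho(x,d\lambda)dx$. Then $(1+\lambda^2)^{-1}\bar\rho\to(1+\lambda^2)^{-1}\xi_\nu\,d\lambda$ narrowly.}
\medskip

{\it Proof}:\ \ Let $H(z)=\int\big(\frac1{\lambda-z}-\frac\lambda{1+\lambda^2}\big)\bar\rho(d\lambda)$. By (3.3) and (3.1),
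$$
H'(z)=\frac{\langle\Psi_z(\cdot,i)k,\Psi_{\bar z}(\cdot,i)k\rangle}{\Psi_z(i,i)}.
$$
We have $\langle R(z)k,R(\bar z)k\rangle=(G^h)'(z)$. By tightness, $|G^h|$ is bounded below on compact subsets of $\C_+$, and $|G^h(is)|\ge c/s$ for $s\ge1$. So (3.2) gives
$$
H'=(G^h)'/G^h+O(h)
$$
locally uniformly in $\C_+$, and the error is $O(h/s^2)$ at $z=is$, $s\ge1$.

Now fix $h$ and $v$, and let $s\to\infty$. Let $R_0$ be the resolvent of $hD$. Then
$$
\|R_0(is)T_v\|\le C\|v\|_2(hs)^{-1/2}\to0,\qquad R=(I+R_0T_v)^{-1}R_0 .
$$
Since $2\pi hs\|R_0(is)e_x\|_2^2=\pi/2$ for all real $x$, it follows that
$$
\im H(is)=2\pi hs\int P(x)\|R(is)e_x\|_2^2\,dx\to\pi/2.
$$
Also $\arg G^h(is)\to\pi/2$. Integrating from $i\infty$ we conclude that $\im H=\arg G^h+O(h)$ locally uniformly. Thus $P_z[\bar\rho]\to P_z[\xi_\nu]$, and Lemma A.2 applies. $\quad\Box$
\medskip

For fixed $R>0$ put
$$
d_\Sigma(w)=\min_{\theta\in\T^N}\|w(y)-U_\Sigma(\theta+\kappa y)\|_{L^2_y(-R,R)}.
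$$

{\bf Lemma 3.4}\ \ {\em Suppose that $h/\im\zeta\to0$, that $\nu_\zeta\to\nu_\Sigma$ narrowly, and that $m_2(\nu_\zeta)\to m_2(\nu_\Sigma)$. Then}
$$
\int P_\zeta(x)\,d_\Sigma\big(v(x+h\,\cdot)\big)^2dx\to0.
$$

{\it Proof}:\ \ The proof has three steps.
\medskip

{\it Step 1}:\ \ Choose disjoint bounded open intervals $I_l\ni\lambda_l$, and define functions of $x$ by
$$
a^h_l=\frac{E(I_l)k}{\gamma_lk},\qquad c^h=Oa^h .
$$
They are bounded in $L^2(P)$. If $F$ is continuous and grows at most linearly, the hypotheses and the spectral theorem give
$$
F(L)k/k=\sum_lF(\lambda_l)\gamma_la_l^h+o(1)\quad\mbox{in }L^2(P).
$$
Take $F=1$, $F=\lambda$ and $F=(\lambda-z)^{-1}$, and use (3.7), (3.8) and (3.2). We obtain, in $L^2(P)$,
$$
c_0^h=1+o(1),\qquad v=2\,\re(\gamma\cdot Aa^h)-m_1(\nu_\Sigma)+o(1),
\eqno{(3.9)}
$$
and $\Psi_z(\cdot,i)=r_z(a^h)+o(1)$. Also $\Psi_z(i,i)\to G_\Sigma(z)\ne0$. Fix $y\in\R$. By (3.1) and (2.5),
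$$
\Psi_z(x+hy,x)=\sum_l\frac{a^h_l(x+hy)\overline{a^h_l(x)}}{\lambda_l-z}-\sum_{j\ge1}\frac{c^h_j(x+hy)\overline{c^h_j(x)}}{\mu_j-z}+o(1)
\eqno{(3.10)}
$$
in $L^1(P)$, locally uniformly in $z\notin\R$. By Cauchy's formula this relation may be differentiated in $z$.
\medskip

{\it Step 2}:\ \ We show that, for $1\le j\le N$ and every $y\in\R$,
$$
c^h_j(x+hy)\overline{c^h_j(x)}-e^{i\kappa_jy}a^h_{j-1}(x+hy)\overline{a^h_{j-1}(x)}\to0\quad\mbox{in }L^1(P).
\eqno{(3.11)}
$$
Let $\sigma^h(x)$ be arbitrary measurable functions with $|\sigma^h|\le1$, and put
$$
\varrho^h(d\lambda)=\int\sigma^h(x)\rho(d\lambda;x+hy,x)P(x)\,dx .
$$
By (2.1), $|\varrho^h|\le(1+o(1))\bar\rho$. By Lemma 3.3, along a subsequence $(1+\lambda^2)^{-1}\varrho^h$ converges narrowly to $(1+\lambda^2)^{-1}\varrho(\lambda)d\lambda$, where $|\varrho|\le\chi_\Sigma$. We may also assume that the integrals against $\sigma^hP\,dx$ of the numerators in (3.10) converge. Call their limits $\alpha_l$ and $\alpha_j'$.

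By (3.4) and (3.10), the distribution
$$
T=\varrho'-iy\varrho-\sum_l\alpha_l\delta_{\lambda_l}+\sum_j\alpha_j'\delta_{\mu_j}
$$
annihilates $(\lambda-z)^{-2}$ for all $z\notin\R$. It therefore annihilates the derivative of every Poisson kernel, so $T'=0$. As $T$ vanishes on $(-\infty,\lambda_0)$, we have $T=0$. Since $\varrho$ vanishes on both sides of the interval $[\lambda_{j-1},\mu_j]$, it equals $\alpha_{j-1}e^{iy(\lambda-\lambda_{j-1})}$ inside it, and $\alpha_j'=e^{i\kappa_jy}\alpha_{j-1}$. Choosing for $\sigma^h$ the conjugate sign of the expression in (3.11), we obtain (3.11).
\medskip

{\it Step 3}:\ \ Choose a measurable $\theta^h:\R\to\T^N$ such that, with $\omega_j^h=e^{i\theta^h_j}$,
$$
|c_j^h-\omega^h_ja_{j-1}^h|=\big||c_j^h|-|a_{j-1}^h|\big|.
$$
By (3.11) with $y=0$ this tends to $0$ in $L^2(P)$. Together with (3.9) this says that $(O-W(\omega^h))a^h=(1,0,\dots,0)+o(1)$. By Lemma 2.3 $(a)$ we get $a^h=a(\omega^h)+o(1)$, and then by (3.9) and (2.6),
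$$
v=U_\Sigma(\theta^h)+o(1)\quad\mbox{in }L^2(P).
\eqno{(3.12)}
$$

Inserting $c_j^h=\omega_j^ha_{j-1}^h+o(1)$ in (3.11) we find
$$
\big|\omega_j^h(x+hy)-e^{i\kappa_jy}\omega_j^h(x)\big|\,|a^h_{j-1}(x+hy)|\,|a_{j-1}^h(x)|\to0\quad\mbox{in }L^1(P).
$$
The functions $a_l^h$ are rarely small. Indeed $ka_l^h\in L^2_+$, $k$ is outer, and $a^h_l(i)=\nu_i(I_l)/\gamma_l\to\gamma_l$. So Jensen's inequality gives $\int P\log|a_l^h|\ge-C$. As $a^h_l$ is bounded in $L^2(P)$, the set where $|a_l^h|<\varepsilon$ has $P$-measure at most $C/|\log\varepsilon|$. It follows that $\omega_j^h(x+hy)-e^{i\kappa_jy}\omega^h_j(x)\to0$ in $P$-measure.

By (3.12) we conclude that $v(x+hy)-U_\Sigma(\theta^h(x)+\kappa y)\to0$ in $L^2(P)$ for each $y$, with a bound uniform in $|y|\le R$. Integration in $y$ finishes the proof. $\quad\Box$
\medskip

The last lemma goes in the opposite direction.
\medskip

{\bf Lemma 3.5}\ \ {\em Let $\zeta=i$ and $h\to0$. Let $\theta^h:\R\to\R^N$ be Lipschitz. Suppose that $v$ and $h\partial_x\theta^h$ are uniformly bounded, and that $h\partial_x\theta^h\to\kappa$ and $v-U_\Sigma(\theta^h)\to0$ a.e. Then $\nu_i\to\nu_\Sigma$ narrowly and $m_2(\nu_i)\to m_2(\nu_\Sigma)$.}
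\medskip

{\it Proof}:\ \ For $p\in\mathbb Z^N$ we have $(hD-p\cdot\kappa)(ke^{ip\cdot\theta^h})\to0$ in $L^2$. By Plancherel's theorem, if $p\ne0$ has nonnegative entries then
$$
\Pi_-(ke^{ip\cdot\theta^h})\to0,\qquad\Pi(ke^{-ip\cdot\theta^h})\to0\quad\mbox{in }L^2.
$$
Let $w_l=\Pi(k\,a_l(e^{i\theta^h}))\in H^1_+$. Expanding $a_l$ and $n_l$ from Lemma 2.3 in their absolutely convergent Fourier series, we obtain in $L^2$
$$
w_l=k\,a_l(e^{i\theta^h})+o(1),\qquad(L-\lambda_l)w_l=\Pi\big(k\,n_l(e^{i\theta^h})\big)+o(1)=o(1),
$$
and also $\langle w_l,k\rangle\to\gamma_l$. Since $k=\sum\gamma_lw_l$, it follows that $\langle F(L)k,k\rangle\to\sum\gamma_l^2F(\lambda_l)$ for bounded continuous $F$. In the same way $\|Lk\|_2^2\to\sum\gamma_l^2\lambda_l^2$. $\quad\Box$

\section{The proof of Theorem 1.1}

We first construct the profile at a fixed time. Objects attached to $(h,v^h)$ now carry a superscript $h$, and their limits carry none. Given $f$, we write
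$$
g_\zeta(\lambda)=P_\zeta[g(\cdot,\lambda)],\qquad M(x)=2\int\lambda g(x,\lambda)\,d\lambda .
$$
Since $|g|\le1$ and $\lambda g\ge0$, we have
$$
\Big(\int|g(x,\lambda)|\,d\lambda\Big)^2\le2M(x).
\eqno{(4.1)}
$$

{\bf Lemma 4.1}\ \ {\em Let $v^h$ be bounded in $L^2$, and suppose that $\psi^h\to\psi$ locally uniformly on $\C_+\times(\C\setminus\R)$. Then $v^h$ has a profile $f$ with $0\le f\le1$, which depends only on $\psi$, and the following hold.

$(a)$ For each $\zeta$, $\nu^h_\zeta$ converges narrowly to the probability measure $\nu_\zeta$ whose Stieltjes transform is given on $\C_+$ by
$$
-zG(\zeta,z)=\psi_z(\zeta)\overline{\psi_{\bar z}(\zeta)}=\exp\int\frac{g_\zeta(\lambda)}{z-\lambda}\,d\lambda .
\eqno{(4.2)}
$$
Its moments satisfy $m_1=\int g_\zeta\,d\lambda$ and $2m_2-m_1^2=P_\zeta[M]$.

$(b)$ $\mathcal M(f)\le\liminf\|v^h\|_2^2$, and $v^h\to\int g\,d\lambda$ weakly in $L^2$.

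$(c)$ If $v^h$ is saturated, then $(v^h)^2\to M$ narrowly and $m_2(\nu^h_\zeta)\to m_2(\nu_\zeta)$ for each $\zeta$.}
\medskip

{\it Proof}:\ \ By Lemma 3.1, $G^h(\zeta,z)\to G(\zeta,z):=-z^{-1}\psi_z(\zeta)\overline{\psi_{\bar z}(\zeta)}$. By Lemma 3.2 the second moments of $\nu_\zeta^h$ are bounded. So $G(\zeta,\cdot)$ is the Stieltjes transform of a probability measure $\nu_\zeta$, and $\nu_\zeta^h\to\nu_\zeta$ narrowly, with convergence of the first moments. In particular $0<\arg G<\pi$ for $z\in\C_+$, and $\psi$ has no zeros.

Since $G$ is the product of a holomorphic and an antiholomorphic function of $\zeta$, the bounded function $\arg G$ is harmonic in $\zeta$ as well as in $z$. It is therefore a double Poisson integral:
$$
\arg G(\zeta,z)=\pi\iint P_\zeta(x)P_z(\lambda)f(x,\lambda)\,dxd\lambda,\qquad0\le f\le1.
\eqno{(4.3)}
$$
Thus $\xi_{\nu_\zeta}(\lambda)=P_\zeta[f(\cdot,\lambda)]$, and Lemma A.1 gives $(a)$.

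Let $F\in C_c(\R)$ be nonnegative. By Lemma 3.3, the Poisson integrals of the positive measures $(\int F(\lambda)\rho^h(x,d\lambda))dx$ converge to that of $\int F(\lambda)f(x,\lambda)d\lambda$. By Lemma A.2, $f$ is the profile of $v^h$.

Let $\mu$ be a vague limit point of $(v^h)^2dx$. By (3.8) and Fatou's lemma,
$$
P_\zeta[M]=2m_2(\nu_\zeta)-m_1(\nu_\zeta)^2\le P_\zeta[\mu]\quad\mbox{for all }\zeta.
$$
Hence $M\,dx\le\mu$, which gives the inequality in $(b)$. By (4.1), $\int g\,d\lambda\in L^2$, and by (3.8), $P_\zeta[v^h]\to P_\zeta[\int g\,d\lambda]$. This proves $(b)$. In the saturated case, comparison of the total masses shows that $\mu=M\,dx$ and that no mass escapes to infinity. Then (3.8) gives $(c)$. $\quad\Box$
\medskip

By (2.2) and Montel's theorem, every bounded family in $L^2$ has a subsequence to which Lemma 4.1 applies. Hence the conclusions of the lemma which do not involve $\psi$ hold for every family which has a profile.
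\medskip

{\it Proof of Theorem 1.1}:\ \ Assertion $(i)$ has just been proved. The rest is done in three steps.
\medskip

{\it Step 1}:\ \ Let $\phi^h$ have the profile $f_0$, and let $\psi^h$ correspond to $u^h(t)$. By (2.2), (2.3), Cauchy's estimates and conservation of the $L^2$ norm, the functions $\psi^h$ are locally Lipschitz in $(t,\zeta,z)$, uniformly in $h$. From any subsequence we extract a further one along which $\psi^h\to\psi$ locally uniformly in all three variables.

Lemma 4.1 now applies to $u^h(t_h)$ whenever $t_h\to t$. It gives a profile $f(\cdot,\cdot,t)$ and the weak limit $u(\cdot,t)=\int g(\cdot,\lambda,t)d\lambda$. By (4.3), $f$ is $*$-weakly continuous in $t$, and it equals $f_0$ at $t=0$.
\medskip

{\it Step 2}:\ \ We show that $f$ is given by (1.2). Fix $b>0$ and let $\zeta=x+ib$. Passing to the limit in (2.3) we get
$$
(\partial_t+z\partial_x)\psi_z(\zeta)=(\partial_xu_+(\zeta))\,\psi_z(\zeta).
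$$
Combine this with the conjugate of the same equation for $\bar z$. By (4.2),
$$
(\partial_t+z\partial_x)\int\frac{g_\zeta}{z-\lambda}\,d\lambda=\partial_xP_\zeta[u]=\partial_x\int g_\zeta\,d\lambda .
\eqno{(4.4)}
$$
Test (4.4) against a real $\varphi\in C_c^\infty(\R^2)$, and use $z/(z-\lambda)-1=\lambda/(z-\lambda)$. We find
$$
\int\frac{r(\lambda)}{z-\lambda}\,d\lambda=0\quad(z\in\C_+),\qquad r(\lambda)=\iint(\partial_t\varphi+\lambda\partial_x\varphi)\,g_{x+ib}(\lambda,t)\,dxdt.
$$
The function $r$ is real, and it is integrable by (4.1). So $r=0$. Letting $b\to0$ we get $\partial_tf+\lambda\partial_xf=0$ in the sense of distributions. Together with the continuity in $t$, this gives (1.2).

The limit does not depend on the subsequence, so (1.2) and (1.3) hold for the whole family. Both $\|u^h(t)\|_2$ and $\mathcal M(f(t))$ are constant in $t$. Hence saturation persists, and Lemma 4.1 $(c)$ completes the proof of $(ii)$.
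\medskip

{\it Step 3}:\ \ Equal profiles give equal limits by $(ii)$. Conversely, suppose that the profiles $f_0$ and $f_0'$ give the same limit at all times. For $z\in\C_+$ put
$$
q(x,t)=\int\frac{g(x,\lambda,t)-g'(x,\lambda,t)}{z-\lambda}\,d\lambda .
$$
By (4.1), $q$ is bounded in $L^2_x$ uniformly in $t\in\R$. By (4.4) with $b\to0$ it satisfies $\partial_tq+z\partial_xq=0$. So $|\widehat q(\xi,t)|=e^{t\xi\,\im z}|\widehat q(\xi,0)|$, which is compatible with the bound only if $q(\cdot,0)=0$. As $z$ is arbitrary, $f_0=f_0'$. $\quad\Box$

\section{The proofs of Theorems 1.2 and 1.3}

Both proofs localize at a Lebesgue point. Let $v^h$ have the profile $f$. By (4.1), the map $x\mapsto g(x,\cdot)$ belongs to $L^1+L^2$ with values in $L^1((1+|\lambda|)d\lambda)$. So for a.e. $x_0$,
$$
g_{x_0+ib}\to g(x_0,\cdot)\quad\mbox{in }L^1((1+|\lambda|)d\lambda)\quad\mbox{as }b\to0.
\eqno{(5.1)}
$$

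{\it Proof of Theorem 1.2}:\ \ Put $v^h=u^h(t)$. This family is saturated by Theorem 1.1. We again proceed in three steps.
\medskip

{\it Step 1}:\ \ Let $x_0\in J$ satisfy (5.1) and $f(x_0,\cdot)=\chi_{\Sigma(x_0)}$. By Lemma 4.1 $(a)$ and Lemma A.1, $\nu_{x_0+ib}\to\nu_{\Sigma(x_0)}$ narrowly as $b\to0$, with convergence of the second moments. By Lemma 4.1 $(a)$ and $(c)$, $\nu^h_{x_0+ib}\to\nu_{x_0+ib}$ in the same sense for fixed $b$. It follows that
$$
\lim_{b\to0}\,\limsup_{h\to0}\int P_{x_0+ib}(x)\,d_{\Sigma(x_0)}\big(v^h(x+h\,\cdot)\big)^2dx=0.
\eqno{(5.2)}
$$
Indeed, otherwise a diagonal sequence $(b_n,h_n)$ with $h_n/b_n\to0$ would contradict Lemma 3.4.
\medskip

{\it Step 2}:\ \ Let $\Delta^h(x)=d_{\Sigma(x)}(v^h(x+h\,\cdot))^2$ for $x\in J$, and $\Delta^h=0$ elsewhere. Averaging over $\theta$ and using Lemma 2.3 $(c)$ and Lemma A.1, we have $d_{\Sigma(x)}(0)^2\le2RM(x)$. Hence
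$$
\Delta^h(x)\le2\int_{-R}^R|v^h(x+hy)|^2dy+4RM(x).
$$
The right side converges narrowly to $8RM$. So any subsequence of $\Delta^h$ has a further subsequence which converges narrowly to some $\Delta\in L^1$, vanishing outside $J$. To prove (1.5) we must show that $\Delta=0$.

By Lusin's theorem, $J$ is covered up to a null set by countably many compact sets $K$ on which $N$ is constant and the edges are continuous. For $x_0\in K$ we have
$$
\Delta^h(x)\le2\,d_{\Sigma(x_0)}\big(v^h(x+h\,\cdot)\big)^2+\varepsilon(x),
$$
where $\varepsilon$ does not depend on $h$. On $K$ we can take $\varepsilon$ continuous with $\varepsilon(x_0)=0$, because $U_\Sigma$ depends continuously on the edges. Off $K$ we can take $\varepsilon=C(1+M)$, by the triangle inequality. For a.e. $x_0\in K$ this gives $P_{x_0+ib}[\varepsilon]\to0$. By (5.2), $P_{x_0+ib}[\Delta]\to0$ for a.e. $x_0\in K$. Thus $\Delta=0$ a.e.
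\medskip

{\it Step 3}:\ \ Let $\varphi\in L^1(\R)$ vanish outside $J_0$. By continuity of translations in $L^1$,
$$
\int\varphi F(v^h)\,dx=\int\varphi(x)\frac1{2R}\int_{-R}^RF(v^h(x+hy))\,dy\,dx+o(1).
$$
The inner average differs from the right side of (1.6) by at most $C\min(1,(\Delta^h(x)/R)^{1/2})+\varepsilon_R(x)$, where
$$
\varepsilon_R(x)=\sup_\theta\Big|\frac1{2R}\int_{-R}^RF\big(U_{\Sigma(x)}(\theta+\kappa(x)y)\big)dy-\int_{\T^N}F(U_{\Sigma(x)})\Big|.
$$
By Weyl's equidistribution theorem, $\varepsilon_R\to0$ boundedly on $J_0$. Letting $h\to0$ and then $R\to\infty$, we obtain (1.6). $\quad\Box$
\medskip

{\it Proof of Theorem 1.3}:\ \ To identify the profile and prove saturation, we may pass to a subsequence which has a profile $f_0$.

In case $(a)$, Lemma 4.1 $(b)$ gives $\int g\,d\lambda=\phi$ and $\int M\le\|\phi\|_2^2$. On the other hand,
$$
M(x)-\phi(x)^2=2\int(\lambda-\phi(x))\big(\chi_{\{\lambda>\phi(x)\}}-f_0(x,\lambda)\big)d\lambda,
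$$
and the integrand is nonnegative. So $f_0=\chi_{\{\lambda>\phi(x)\}}$ and $M=\phi^2$.

In case $(b)$ we may also assume that $(\phi^h)^2$ converges $*$-weakly in $L^\infty$ to a function $\mu$. Let $x_0$ be a Lebesgue point of $\mu$ which satisfies (5.1) and has a neighborhood as in the definition of a wave train. Let $\zeta_n=x_0+i/n$. Choose $h_n\le n^{-2}$ so small that
$$
G^{h_n}(\zeta_n,z)-G(\zeta_n,z)\to0\quad(z\in\C_+),\qquad P_{\zeta_n}[(\phi^{h_n})^2-\mu]\to0.
$$
Extend $\theta^h$ affinely, with slope $\kappa(x_0)/h$, outside a compact neighborhood of $x_0$. After the change of variable which takes $\zeta_n$ to $i$, the hypotheses of Lemma 3.5 hold with $\Sigma=\Sigma_0(x_0)$. Hence $G(\zeta_n,\cdot)\to G_{\Sigma_0(x_0)}$. By (4.2) and (5.1), this means that $f_0(x_0,\cdot)=\chi_{\Sigma_0(x_0)}$. By Lemma 3.5, (3.8) and Lemma A.1 we also get $\mu(x_0)=M(x_0)$. Since $\phi^h$ does not depend on $h$ outside a bounded interval, $\|\phi^h\|_2^2\to\int\mu=\mathcal M(f_0)$.

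In both cases (1.2) shows that $f(x,\cdot,t)$ is the characteristic function of the set (1.7). A shear preserves the property of having locally finite perimeter. By the slicing theorem for $BV$ functions \cite[Section 3.11]{AFP}, for a.e. $x$ the set (1.7) therefore agrees a.e. with a locally finite union of intervals. If the initial edges lie in $[-C,C]$, this set contains $(C,\infty)$ and does not meet $(-\infty,-C)$. So it is a finite-gap set, and Theorem 1.2 applies. $\quad\Box$
\medskip

{\bf Remark}\ \ Every $f_0$ with $0\le f_0\le1$ and $\mathcal M(f_0)<\infty$ is the profile of a saturated family. To see this, divide $[-n,n]^2$ into squares of side $n^{-3}$. In each square replace $f_0$ by the characteristic function of a horizontal strip with the same integral, and outside $[-n,n]^2$ replace it by $\chi_{\{\lambda>0\}}$. The resulting functions $f_n$ tend to $f_0$ $*$-weakly, and $\mathcal M(f_n)\to\mathcal M(f_0)$. By Theorem 1.3, each $f_n$ is the profile of a saturated wave train with piecewise constant spectrum. A diagonal argument gives the required family.

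\section*{Appendix: Herglotz functions}

The first lemma is a case of the exponential representation of Aronszajn and Donoghue \cite{AD}. We include the short proofs.
\medskip

{\bf Lemma A.1}\ \ {\em Let $\nu$ be a probability measure with finite second moment and Stieltjes transform $G$. Let $g=\chi_{\{\lambda>0\}}-\xi_\nu$. Then for $z\in\C_+$,}
$$
-zG(z)=\exp\int\frac{g(\lambda)}{z-\lambda}\,d\lambda,\qquad\int g\,d\lambda=m_1,\qquad2\int\lambda g\,d\lambda=2m_2-m_1^2 .
$$

{\it Proof}:\ \ The function $q=\log(-zG)$ has imaginary part $-\pi P_z[g]$. Hence, for a real constant $c$,
$$
q(z)=c+\int\Big(\frac1{z-\lambda}+\frac\lambda{1+\lambda^2}\Big)g\,d\lambda .
$$
Along $z=is$, $s\to\infty$, we have
$$
q(z)=m_1z^{-1}+(m_2-\tfrac12m_1^2)z^{-2}+o(s^{-2}).
$$
Take real parts and recall that $\lambda g\ge0$. Monotone convergence gives first $c=-\int\lambda g/(1+\lambda^2)$, and then $\int\lambda g=m_2-\frac12m_1^2$. In particular $g\in L^1$, and the imaginary parts give $\int g=m_1$. $\quad\Box$
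\medskip

{\bf Lemma A.2}\ \ {\em Let $\mu_n$ be positive measures on $\R$, and let $\xi\in L^\infty$. If $P_z[\mu_n]\to P_z[\xi]$ for all $z\in\C_+$, then $(1+\lambda^2)^{-1}\mu_n\to(1+\lambda^2)^{-1}\xi\,d\lambda$ narrowly.}
\medskip

{\it Proof}:\ \ The measures $(1+\lambda^2)^{-1}\mu_n$ have bounded mass. Any limit point on $\R\cup\{\infty\}$ represents the positive harmonic function $P_z[\xi]$. By uniqueness in the Herglotz representation it equals $(1+\lambda^2)^{-1}\xi\,d\lambda$, with no mass at $\infty$. $\quad\Box$

\end{document}
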